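\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmT}{Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notations}[thm]{Notations}
\numberwithin{equation}{section}
\newcommand{\sA}{{\mathcal A}}\newcommand{\sB}{{\mathcal B}}
\newcommand{\sD}{{\mathcal D}}\newcommand{\sE}{{\mathcal E}}
\newcommand{\sF}{{\mathcal F}}\newcommand{\sG}{{\mathcal G}}
\newcommand{\sL}{{\mathcal L}}\newcommand{\sM}{{\mathcal M}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\C}{{\mathbb C}}\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}\newcommand{\Z}{{\mathbb Z}}
\newcommand{\m}{{\bf m}}
\newcommand{\rk}{\operatorname{rk}}\newcommand{\ch}{\operatorname{ch}}
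\newcommand{\gr}{\operatorname{gr}}\newcommand{\tr}{\operatorname{tr}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\Proj}{\operatorname{Proj}}\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\tw}[1]{\langle #1\rangle}
\newcommand{\fl}[1]{\lfloor #1\rfloor}

\begin{document}
\title{$F$-thresholds $c^I({\bf m})$ for projective surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be a three dimensional standard graded domain over $\C$ and let $I$ be
a homogeneous ideal of finite colength. We prove that the $F$-thresholds
$c^I(\m)$ of the reductions mod $p$ converge, and we give a formula for the
limit which involves only characteristic $0$. The Harder--Narasimhan slopes
that compute the limit in dimension two are replaced by the second Chern
characters of parabolic Higgs bundles mapping to the syzygy bundle.

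The result is deduced from a theorem on the Frobenius pull backs of an
arbitrary vector bundle on a smooth surface. The same theorem gives, apart from
one boundary value, a numerical criterion for $F$-ampleness on surfaces.
\end{abstract}

\maketitle

\section{Introduction}

By a {\em graded pair} $(R,I)$ we mean a standard graded domain $R$ over an
algebraically closed field, with a homogeneous ideal $I$ primary to the
irrelevant ideal $\m$. In characteristic $p>0$ the pair has the
{\em $F$-threshold} ([MTW], [HMTW], [DNP])
$$c^I(\m)=\lim_{q=p^e\to\infty}
\frac{\max\{n\mid \m^n\not\subseteq I^{[q]}\}}{q}.$$

Now let $(R,I)$ be a graded pair over $\C$. Choose a spread over a finitely
generated ring $A\subset\C$, and let $(R_s,I_s)$ be the geometric fibre at a
closed point $s\in\Spec A$. We write $\lim_s a_s=a$ if, for every
$\epsilon>0$, the inequality $|a_s-a|<\epsilon$ holds at all closed points of
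some nonempty open subset of $\Spec A$. When $A$ lies in a number field this is
the ordinary limit as $p\to\infty$. We ask whether $\lim_s c^{I_s}(\m_s)$
exists, and how to read it off from $(R,I)$. In dimension two Trivedi,
extending joint work with Watanabe [TW], answered both questions.

\begin{thmT}[{[T], Theorems B and D}]
If $\dim R=2$ then the limit exists and equals $1-\mu_{\min}(V_t)/d$. Here $d$
is the multiplicity of $R$, and $V_t$ is the $\mu$-reduction bundle of the
syzygy bundle of $I$, on the normalization of $\Proj R$.
\end{thmT}

(See also [Li] for curves in a fixed characteristic, and [RS] for another
approach to thresholds in characteristic $0$.)

Two facts about a bundle $E$ on a curve lie behind this theorem. The cohomology
of $F^{e*}E$ is governed by its Harder--Narasimhan (HN) slopes. Moreover a
subbundle which destabilizes $F^*E$ by a large amount is horizontal for the
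canonical connection, hence comes from $E$ ([SB], [T1]).

On a surface the $F$-threshold is decided by $H^1$, which is no longer the top
cohomology and is not governed by slopes. The natural substitute for a
destabilizing subbundle is a map $P\to F^*E$ which may have a kernel, as in
tilt stability ([B], [AB]). Even if $P$ carries a compatible connection, this
connection may have poles and nonzero $p$-curvature, and then Cartier descent
does not apply. We show that $P$ can be chosen with logarithmic poles and
nilpotent $p$-curvature. It then descends to a parabolic Higgs bundle.

To state the result, let $X$ be a smooth complex projective surface, $H$ a very
ample divisor, $E$ a vector bundle and $\Lambda$ an $\R$-divisor on $X$. A
{\em Higgs obstruction} for the twisted bundle $E\tw{\Lambda}$ is a nilpotent
parabolic Higgs bundle $B_*$ on a blow up of $X$, with a Higgs map $u$ to the
pull back of $(E,0)$, such that after twisting by $\Lambda$
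\begin{enumerate}
\item the Higgs quotients of $B_*$ have degree $\geq0$,
\item the Higgs subsheaves of $\ker u$ have degree $\leq 0$, and
\item $\ch_2(B_*\tw{\Lambda})>\ch_2(E\tw{\Lambda})$.
\end{enumerate}
The details are in Definition~\ref{obs}. For a $\Q$-divisor $L$ put
$$\tau_\infty(E,L)=\sup\{t\in\R\mid E\tw{L+tH}\ \text{is not nef, or has a
Higgs obstruction}\},$$
and $\tau_\infty(E)=\tau_\infty(E,0)$.

\begin{thmA}
Let $(R,I)$ be a graded pair over $\C$ with $\dim R=3$. Then
\begin{enumerate}
\item $c^I_\infty(\m):=\lim_s c^{I_s}(\m_s)$ exists.
\item Suppose $X=\Proj R$ is smooth, and take $H=\sO_X(1)$. List homogeneous
generators $f_1,\ldots,f_\mu$ of $I$ by increasing degree. Then
$$c^I_\infty(\m)=\min_j\ \tau_\infty\bigl({\rm Syz}(f_1,\ldots,f_j)\bigr),$$
where $j$ runs over the indices for which $(f_1,\ldots,f_j)$ is $\m$-primary.
\end{enumerate}
\end{thmA}

For singular $\Proj R$ the corresponding formula is (\ref{sing}). Theorem~A
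comes from a statement about all vector bundles. In characteristic $p$ let
$\tau(E,L)$ be the infimum of the $t$ for which the Frobenius pull backs of
$E\tw{L+tH}$ satisfy Serre vanishing (Definition~\ref{tau}).

\begin{thmB}
For every vector bundle $E$ and $\Q$-divisor $L$ on a smooth complex projective
surface,
$$\lim_s\tau(E_s,L_s)=\tau_\infty(E,L).$$
\end{thmB}

A bundle $E$ in characteristic $p$ is {\em $F$-ample} if
$H^i(F^{e*}E\otimes\sG)=0$ for every coherent $\sG$, all $i>0$ and $e\gg0$.
Arapura [A] calls a complex bundle $F$-ample if its reductions are so over a
nonempty open set. He describes this property without reduction mod $p$ on
curves and on projective spaces. For surfaces we obtain the following.

\begin{thmC}
Let $E$ be a vector bundle on a smooth complex projective surface.
\begin{enumerate}
\item If $\tau_\infty(E)<0$ then $E$ is $F$-ample.
\item If $E_s$ is $F$-ample for a Zariski dense set of closed points $s$, then
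$\tau_\infty(E)\leq0$.
\end{enumerate}
\end{thmC}

Conditions (1)--(3) are modelled on the Chern degree functions of Lahoz and
Rojas [LR], which are defined by tilt stability for sheaves without Higgs field
or parabolic structure. Frobenius pull backs of tilt semistable objects are
studied in [LLPZ], with a view to Bogomolov--Gieseker inequalities. To pass
between connections and Higgs bundles we use the correspondence of Ogus and
Vologodsky [OV], in the form given by Lan, Sheng and Zuo [LSZ].

The sections are arranged as follows.

Section~2 contains the definition of $\tau$ and some estimates that are uniform
in $p$.

In Section~3 we define Higgs obstructions, and show that each of them produces
cohomology in almost all reductions.

Sections~4 and~5 prove the converse. In Section~4 a single cohomology class in
characteristic $p$ is turned into a logarithmic connection whose rank and polar
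divisor are bounded independently of $p$. In Section~5 we replace this
connection by an extremal one, show that its $p$-curvature is nilpotent, and
lift the resulting Higgs bundle to characteristic $0$. This proves Theorems~B
and~C.

Section~6 deduces Theorem~A.

\section{The threshold $\tau$ of a vector bundle}

\begin{notations}
A surface is an integral projective scheme of dimension two over an
algebraically closed field. We write $F$ for the absolute Frobenius map and
$q=p^e$. A sheaf or complex is {\em acyclic} if it has no (hyper)cohomology in
positive degrees. The slope of a torsion free sheaf with respect to a very
ample divisor $H$ is $\mu=c_1\cdot H/\rk$. Connections are integrable unless we
say otherwise.
\end{notations}

\subsection{Regularity}

\begin{defn}\label{tau}
Let $X$ be a surface in characteristic $p$ with a very ample divisor $H$, a
vector bundle $E$ and a $\Q$-divisor $L$, where $L=0$ if $X$ is singular. Then
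$\tau(E,L)$ is the infimum of the real numbers $t$ with the following property:
for every coherent sheaf $\sG$ there is $e_0$ such that
$$F^{e*}E(\fl{qL}+jH)\otimes\sG\quad\text{is acyclic for all }e\geq e_0
\text{ and }j\geq tq.$$
We put $\tau(E)=\tau(E,0)$.
\end{defn}

For $X$ smooth and $t\in\Q$ we have $\tau(E,L+tH)=\tau(E,L)-t$. We shall use
Fujita's vanishing theorem [F]: given $\sG$, the sheaf $\sG(jH+N)$ is acyclic
for all large $j$, uniformly in the nef divisor $N$.

\begin{lemma}\label{reg}
Let $\sE$ be an $m$-regular vector bundle on a surface $X$, and let
$c=\max\{1,{\rm reg}\,\sO_X\}$. There is an exact sequence
$$\sO_X(-m-c)^{\oplus a}\longrightarrow\sO_X(-m)^{\oplus b}
\longrightarrow\sE\longrightarrow0.$$
Let $g:X'\to X$ be a morphism of surfaces or a power of $F$, and let $\sG$ be
coherent on $X'$. If $g^*\sO_X(-m)\otimes\sG$ and $g^*\sO_X(-m-c)\otimes\sG$
are acyclic, so is $g^*\sE\otimes\sG$.
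\end{lemma}

\begin{proof}
The sequence is [A, Corollary~3.2]. The rest follows from right exactness and
the vanishing of $H^3$.
\end{proof}

Taking $g=F^e$, we see that $E$ is $F$-ample if and only if $\tau(E)<0$.

\subsection{Reduction mod $p$}\label{ultra}

A sequence of closed points of $\Spec A$ is {\em generic} if each nonzero
element of $A$ vanishes at only finitely many of them. As $A$ is countable, to
prove $\lim_s a_s=a$ it suffices to prove $a_s\to a$ along every generic
sequence and every nonprincipal ultrafilter on its index set. Fix such a
sequence and ultrafilter. ``Almost all'', $O(\cdot)$ and $o(\cdot)$ refer to
this ultrafilter. In particular $p\to\infty$.

The ultraproduct ${\bf k}$ of the fields $k_s=\overline{k(s)}$ is algebraically
closed, contains $A$, and has the cardinality of $\C$. We may therefore
identify ${\bf k}$ with $\C$ over $A$. This has two consequences.

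\begin{enumerate}
\item[(R1)] Any finite collection of varieties, coherent sheaves and maps over
$\C$ has reductions over almost all $k_s$. They inherit constructible
properties, and they lift to $W_2(k_s)$. Indeed, the collection is defined over
a finitely generated ring $A'\supseteq A$, smooth over $\Z$, and the inclusion
$A'\subset{\bf k}$ is given by homomorphisms $A'\to k_s$.
\item[(R2)] A sequence of objects over the $k_s$ which lies in a bounded family
is the reduction of an object over $\C$. Indeed, if $T$ is of finite type over
$A'$, then $T({\bf k})$ is the ultraproduct of the sets $T(k_s)$.
\end{enumerate}

We usually denote an object and its reductions by the same letter. A statement
involving $p$ is a statement about almost all reductions.

\begin{lemma}\label{first}
Let $X$ be smooth, and let $X,H,E,L$ be given over $\C$. If $F^*E(\fl{pL})$ is
$m$-regular, then $\tau(E,L)\leq(m+O(1))/p$ on the reductions.
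\end{lemma}

\begin{proof}
The coefficients of $\Delta=\fl{qL}-(q/p)\fl{pL}$ lie in $[0,q/p]$. Hence
$\Delta+c'(q/p)H$ is nef for some integer $c'=O(1)$. Apply Lemma~\ref{reg} with
$g=F^{e-1}$, and Fujita's theorem.
\end{proof}

\subsection{Slopes}

\begin{lemma}\label{slopes}
Let $Y$ be a smooth complex surface with a very ample line bundle $\sA$ and a
simple normal crossing (snc) divisor $D$. Let $\sF$ be a torsion free sheaf of
rank at most $r$ on a reduction of $Y$. The following hold with constants
depending only on $Y,\sA,D,r$.
\begin{enumerate}
\item Let $b\geq1$. If $\mu_{\max}(\sF)\leq b$ then $h^0(\sF)=O(b^2)$. If
$\mu_{\min}(\sF)\geq-b$ then $h^2(\sF)=O(b^2)$.
\item Suppose $\sF$ has a connection or a Higgs field with logarithmic poles
along $D$. If all invariant subsheaves have slope $\leq b$ then
$\mu_{\max}(\sF)\leq b+O(1)$. If all invariant torsion free quotients have
slope $\geq b$ then $\mu_{\min}(\sF)\geq b-O(1)$.
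\item For every $e$, we have
$\mu_{\max}(F^{e*}\sF)\leq p^e(\mu_{\max}(\sF)+O(1))$ and
$\mu_{\min}(F^{e*}\sF)\geq p^e(\mu_{\min}(\sF)-O(1))$.
\end{enumerate}
\end{lemma}

\begin{proof}
These estimates are well known ([SB], [L]).

(1) We may assume that $\sF$ is generated by its sections. Then it has a
filtration whose quotients are torsion free of rank one and have a nonzero
section. Their degrees lie in $[0,rb]$. A line bundle of degree $d\geq0$ has
$h^0\leq(d+1)^2$, by repeated restriction to a smooth curve in $|\sA|$. For
$h^2$ use Serre duality.

(2) Choose $c$ with $T_Y(-\log D)\otimes\sA^c$ globally generated. If a step
$\sF_i$ of the HN filtration is followed by a drop in slope of more than
$c\,\sA^2$, then the linear map $T_Y(-\log D)\otimes\sF_i\to\sF/\sF_i$
vanishes, so $\sF_i$ is invariant. Apply the hypothesis to the first
(respectively last) such step, or to $\sF$ if there is none.

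(3) By Cartier descent, the horizontal subsheaves of $F^*\sF$ come from $\sF$.
Apply (2) and iterate.
\end{proof}

\section{Parabolic Higgs bundles and Higgs obstructions}

\subsection{Higgs obstructions}

Let $Y$ be a smooth surface with an snc divisor $D$. The letters $Z,Z'$ denote
components of $D$.

\begin{defn}
A {\em parabolic Higgs bundle} $B_*$ on $(Y,D)$ consists of a vector bundle
$B$, a nilpotent Higgs field $\theta:B\to B\otimes\Omega^1_Y(\log D)$ (so
$\theta\wedge\theta=0$), and for each $Z$ a flag of $\theta$-stable subbundles
with real weights
$$0=B_{Z,0}\subset\cdots\subset B_{Z,l}=B|_Z,\qquad
0\leq w_{Z,1}\leq\cdots\leq w_{Z,l}\leq1.$$
\end{defn}

Let $r_{Z,j}$ and $d_{Z,j}$ be the rank and degree of $B_{Z,j}/B_{Z,j-1}$. At a
node $y\in Z\cap Z'$ let $r_{y,j,j'}$ be the dimensions of the bigraded pieces
of the two flags on the fibre of $B$. Our sign convention for the weights is
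fixed by
\begin{equation}\label{chern}
\begin{aligned}
c_1(B_*)&=c_1(B)-\sum w_{Z,j}r_{Z,j}Z,\\
\ch_2(B_*)&=\ch_2(B)-\sum w_{Z,j}d_{Z,j}+\frac12\sum w_{Z,j}^2r_{Z,j}Z^2
+\sum w_{Z,j}w_{Z',j'}r_{y,j,j'},
\end{aligned}
\end{equation}
where each node is counted once. A saturated subsheaf $B'\subseteq B$ inherits
flags at the generic points of $D$, so $c_1(B'_*)$ is defined. For an
$\R$-divisor $\Lambda$ we put
$\ch_2(B_*\tw{\Lambda})=\ch_2(B_*)+c_1(B_*)\cdot\Lambda+\rk(B)\Lambda^2/2$, and
likewise for ordinary bundles.

\begin{defn}\label{obs}
Let $E$ be a vector bundle and $\Lambda$ an $\R$-divisor on a smooth complex
surface $X$. A {\em Higgs obstruction} for $E\tw{\Lambda}$ consists of a
birational morphism $\rho:Y\to X$ from a smooth surface, an snc divisor $D$ and
a very ample line bundle $\sA$ on $Y$, a parabolic Higgs bundle $B_*$ on
$(Y,D)$ (possibly zero), and a map $u:B\to\rho^*E$ with
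$(u\otimes1)\theta=0$. Writing
$\deg B'_*=(c_1(B'_*)+\rk(B')\rho^*\Lambda)\cdot\sA$, we require:
\begin{enumerate}
\item[(O1)] $\deg B'_*\leq\deg B_*$ for every saturated $\theta$-stable
$B'\subseteq B$;
\item[(O2)] $\deg B'_*\leq0$ for every saturated $\theta$-stable
$B'\subseteq\ker u$;
\item[(O3)] $\ch_2(B_*\tw{\rho^*\Lambda})>\ch_2(E\tw{\Lambda})$.
\end{enumerate}
\end{defn}

\subsection{The inverse Cartier transform}\label{cartier}

Let $(Y,D)$ be in characteristic $p$, with a lifting to $W_2$. Cover $Y$ by
charts $U_\alpha$ with coordinates $x_1,x_2$, each a unit or an equation of a
component of $D$, such that the $\dlog x_i$ form a basis of
$\Omega^1_Y(\log D)$. The Frobenius liftings $x_i\mapsto x_i^p$ give linear
maps ([DI], [EV, \S10])
$$\zeta_\alpha:F^*\Omega^1_Y(\log D)\to\Omega^1_Y(\log D),\qquad
h_{\alpha\beta}:F^*\Omega^1_Y(\log D)\to\sO_Y$$
on $U_\alpha$ and on $U_\alpha\cap U_\beta$. The $h_{\alpha\beta}$ form a
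cocycle, and
\begin{equation}\label{DI}
\zeta_\alpha(F^*\dlog x_i)=\dlog x_i,\qquad
d\bigl(h_{\alpha\beta}(F^*\omega)\bigr)
=(\zeta_\beta-\zeta_\alpha)(F^*\omega).
\end{equation}
For a logarithmic connection $\nabla$, let $\xi_i$ be the action of
$x_i\partial/\partial x_i$. The $p$-curvature is
$\psi=\sum\psi_i\,F^*\dlog x_i$, where the $\psi_i=\xi_i^p-\xi_i$ are commuting
horizontal endomorphisms.

The next proposition is the correspondence of [OV] and [LSZ]; see [Sc] and [KS]
for logarithmic and parabolic versions. We recall the construction, since we
need to keep track of Chern classes.

\begin{prop}\label{OV}
A parabolic Higgs bundle $B_*$ of rank $r<p$ with weights in
$\frac1p\Z\cap[0,1)$ determines a vector bundle $P=C^{-1}B_*$ with a
logarithmic connection. Every logarithmic connection on a vector bundle of rank
$<p$ with nilpotent $p$-curvature arises in this way, with distinct weights on
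each $Z$. Moreover:
\begin{enumerate}
\item $c_1(P)\equiv p\,c_1(B_*)$ and $\ch_2(P)=p^2\ch_2(B_*)$.
\item Saturated horizontal $P'\subseteq P$ correspond to saturated
$\theta$-stable $B'\subseteq B$, and $c_1(P')\equiv p\,c_1(B'_*)$.
\item For a vector bundle $E$, horizontal maps $P\to F^*E$ correspond to maps
$u:B\to E$ with $(u\otimes1)\theta=0$. Their kernels correspond under (2).
\item If the weights on $Z$ are distinct, then the residue along $Z$ has
eigenvalues $pw_{Z,j}$. The degree of the $j$-th generalized eigenbundle
differs from $p\,d_{Z,j}$ by at most $pr\,(|Z^2|+Z\cdot(D-Z))$.
\end{enumerate}
\end{prop}

\begin{proof}
Two flags in a vector space have a common adapted basis. So $B$ has local bases
$\{b\}$ adapted to the flags. Let $P^\circ\subseteq F^*B$ be spanned by the
sections $x_1^{pw_1}x_2^{pw_2}F^*b$, where $w_i$ is the weight of $b$ along
$x_i=0$ (and $w_i=0$ if $x_i$ is a unit). This does not depend on the basis. It
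is stable under the canonical connection $\nabla^\circ$, with logarithmic
poles, and under $\psi=F^*\theta$. By (\ref{DI}) the connections
$\nabla^\circ-\zeta_\alpha\psi$ on $P^\circ|_{U_\alpha}$ glue along
$\exp(-h_{\alpha\beta}\psi)$. This defines $P$. As $\psi_i^p=0$, its
$p$-curvature is $\psi$.

Conversely, given $P$ with nilpotent $p$-curvature $\psi$, the opposite twist
gives $(P^\circ,\nabla^\circ)$ with zero $p$-curvature, on which $\psi$ is
horizontal. Now $\xi_i^p=\xi_i$ on $P^\circ$, so it has local bases of common
eigenvectors $v$, with eigenvalues $a_i\in\{0,\ldots,p-1\}$. Let $B$ be the
sheaf of horizontal sections of $P^\circ((p-1)D)$, a module over
$\sO_Y^p\cong\sO_Y$. It has the local basis $x_1^{-a_1}x_2^{-a_2}v$. The order
of the pole along $Z$, divided by $p$, defines the flag and the weights on
$B|_Z$, and $\psi$ induces $\theta$. The two constructions are inverse to each
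other.

(1) Scaling $h_{\alpha\beta}$ deforms the bundle $P$ to $P^\circ$. We pass from
$F^*B$ to $P^\circ$ one component at a time. Along $Z$ the successive quotients
are the sheaves $F^*(B_{Z,j}/B_{Z,j-1})(-iZ)$ with $0\leq i<pw_{Z,j}$, lowered
in degree by $\sum_{j'}pw_{Z',j'}r_{y,j,j'}$ at each node $y$ on a component
$Z'$ already treated. A bundle $Q$ on $Z$ has
$\ch_2=\deg Q-\rk(Q)Z^2/2$ on $Y$. Summing gives (\ref{chern}).

(2) At the generic point, a subspace is $\nabla$-stable if and only if it is
stable under $\nabla^\circ$ and $\psi$. Now use Cartier descent. The gluing
maps are unipotent, so they do not change determinants.

(3) A horizontal map $P\to F^*E$ kills $\psi$, so it is the same as a
horizontal map $P^\circ\to F^*E$ killing $\psi$. A horizontal section of $F^*E$
with poles of order $<p$ comes from a section of $E$.

(4) The $j$-th eigenbundle of $P^\circ|_Z$ is
$F^*(B_{Z,j}/B_{Z,j-1})(-pw_{Z,j}Z)$, modified at the nodes as in (1). The
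generalized eigenbundle of $P|_Z$ is a unipotent twist of it.
\end{proof}

\subsection{The lower bound}

From now until the end of Section~5, $X,H,E,L$ are as in Theorem~B.

\begin{prop}\label{lower}
If $E\tw{L+tH}$ is not nef, or has a Higgs obstruction, then
$\tau(E_s,L_s)\geq t$ for almost all $s$.
\end{prop}

\begin{proof}
If $\tau(E_s,L_s)<t$ then $F^{e*}E_s(\fl{qL}+\lceil qt\rceil H)$ is $0$-regular
for $e\gg0$, so $E_s\tw{L+tH}$ is nef. A curve violating nefness over $\C$ has
reductions that do the same. This settles the first case.

Now take a Higgs obstruction, and let $\Delta>0$ be the difference of the two
sides of (O3). On the reductions replace each weight $w$ by $\fl{(p-1)w}/p$.
Then (O1) and (O2) hold there with an error $o(1)$. For if subsheaves $B'_s$
violated them by a fixed amount, their degrees would be bounded below. They
would form a bounded family by Grothendieck's lemma [HL, 1.7.9], and (R2) would
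give a violation over $\C$.

Let $P=C^{-1}B_*$ and $K=\ker(P\to F^*\rho^*E)$. Apply $F^{(e-1)*}$ and twist
by $\rho^*(\fl{qL}+\lceil qt\rceil H)$, to get an exact sequence
$0\to K_q\to P_q\to E_q$. By Proposition~\ref{OV} and Lemma~\ref{slopes}, we
have $h^0(K_q)=o(q^2)$ and $h^2(P_q)=o(q^2)$, uniformly in $e$. Hence
$h^0(E_q)\geq\chi(P_q)-o(q^2)$, and by Riemann--Roch
$$h^1(E_q)\geq h^0(E_q)-\chi(E_q)\geq(\Delta-o(1))q^2>0
\quad\text{for all }e\geq1.$$
Since $R\rho_*\sO_Y=\sO_X$, this gives $\tau(E_s,L_s)\geq t$.
\end{proof}

\section{From a cohomology class to a logarithmic connection}

\begin{notations}\label{hyp}
In this section and the next we assume that $E\tw{L}$ is ample over $\C$, and
that $\tau(E_s,L_s)>2\epsilon$ for some $\epsilon>0$ and almost all $s$. Our
aim is a Higgs obstruction for $E\tw{L+tH}$ with $t>0$.

On the reductions let $V=F^*E^\vee$, with its canonical connection, and put
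$$\sF\{j\}=\sF\otimes\sO_X(K_X-\fl{pL}+jH),\qquad \sM_j=\sO_X\{j\}^{-1}.$$
The {\em level} of a semistable sheaf $\sF$ is the real number $\lambda$ with
$\deg\sF\{\lambda\}=0$. The levels of a torsion free sheaf are those of its HN
factors. Thus $\sM_j$ has level $j$, and ${\rm Hom}(\sF,\sF')=0$ if all levels
of $\sF$ are smaller than all levels of $\sF'$.
\end{notations}

Ampleness is an open condition. So for $j\leq-\epsilon p/2$, the dual of
$V\{j\}$ stays ample after twisting by $-(\epsilon p/3)H$. Hence, for such $j$,
\begin{equation}\label{neg}
H^0(X,V\{j\})=0\quad\text{and}\quad H^0(C,V\{j\}\otimes\sB)=0,
\end{equation}
where $C$ is any integral curve mapping nontrivially to $X$, and $\sB$ is a
line bundle on $C$ of degree at most $(\epsilon p/3)H\cdot C$.

Put $m_0=-\lceil\epsilon p\rceil$. By Lemma~\ref{first}, $F^*E(\fl{pL})$ is not
$(1-m_0)$-regular. Serre duality and (\ref{neg}) then give
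$H^1(V\{m_0\})\neq0$.

\begin{lemma}\label{inj}
There is $\delta\in(0,\epsilon/4)$, independent of $p$, with the following
property. If $m_0\leq m\leq m+d\leq m_0+\delta p$, then every nonzero section
of $\sO_X(dH)$ acts injectively on $H^1(V\{m\})$. In particular
$H^1(V\{m\})\neq0$.
\end{lemma}

\begin{proof}
If $\Gamma$ is the divisor of the section, the kernel is a quotient of
$H^0(V\{m+d\}|_\Gamma)$. The sheaf $\sO_\Gamma$ is filtered by sheaves
$\sO_C(-\Gamma')$, with $C$ integral and $0\leq\Gamma'\leq\Gamma$. By
adjunction $-C^2\leq2+K_X\cdot C$. Therefore
$$-\Gamma'\cdot C\leq dH^2\,(2+|K_X\cdot C|)=O(d)\,H\cdot C.$$
For small $\delta$ we may apply (\ref{neg}).
\end{proof}

\subsection{A meromorphic connection of bounded rank}

For a map $\phi:V\to N$ we write $G(\phi)$ for the complex $[V\to N]$ in
degrees $-1$ and $0$.

\begin{prop}\label{mero}
There are integers $m\in[m_0,m_0+\delta p/4]$ and
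$\nu\in[m_0+\delta p/2,m_0+3\delta p/4]$, a vector bundle $N$ of rank $O(1)$,
an effective divisor $\Gamma$ of degree $O(1)$, a connection
$\nabla:N\to N(\Gamma)\otimes\Omega^1_X$, and a horizontal map $\phi:V\to N$
such that
\begin{enumerate}
\item $\phi$ induces zero on $H^1(V\{m\})$;
\item $(\coker\phi)\{m\}$ is generically generated by global sections;
\item for each coherent sheaf $\sG$ over $\C$, the complex
$G(\phi)\otimes\sG\{j\}$ is acyclic for all $j\geq\nu+O(1)$.
\end{enumerate}
\end{prop}

\begin{proof}
For $m$ and $\nu$ in the stated ranges, consider the universal extension
$$0\longrightarrow V\longrightarrow U_m\longrightarrow
H^1(V\{m\})\otimes\sM_m\longrightarrow0.$$
The map $H^1(V\{m\})\to H^1(U_m\{m\})$ is zero. Let $U_m^+$ be the part of the
HN filtration with levels $<\nu$, and put $N_{m,\nu}=U_m/U_m^+$.

\vspace{5pt}\noindent{\em Step 1: bounds.}
The image of $V$ in $N_{m,\nu}$, twisted by $\{\nu\}$, has degree at least
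$-O(p)$, because $V\{j\}$ is globally generated for some $j=O(p)$. The cokernel
$Q$ is a quotient of $U_m/V$, so $\deg Q\{\nu\}\geq(\nu-m)\rk Q$. On the other
hand $\deg N_{m,\nu}\{\nu\}\leq0$. Hence
\begin{equation}\label{bd}
\rk N_{m,\nu}=O(1),\qquad -O(p)\leq\deg N_{m,\nu}\{\nu\}\leq0.
\end{equation}
The same argument shows that $U_m$ has only $O(1)$ levels
$\geq m_0+3\delta p/8$.

\vspace{5pt}\noindent{\em Step 2: differentiating.}
Let $\sD^1$ be the bimodule of differential operators of order $\leq1$. The
bundle $\sD^1\otimes\sM_m$ is an extension of $T_X\otimes\sM_m$ by $\sM_m$.
Choose a positive integer $c_1=O(1)$ such that $\sO_X(c_1H)$ and $T_X(c_1H)$
are $0$-regular. Put $m'=m+c_1$ and $N'=N_{m',\nu}$, assuming
$m'\leq m_0+\delta p/4$.

By Lemma~\ref{reg}, the bundle $\sB=\sD^1\otimes(U_m/V)$ is a quotient of a sum
of copies of $\sM_{m'}$, with kernel a quotient of a sum of copies of
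$\sM_{m'+c}$. As ${\rm Hom}(\sM_{m'+c},N')=0$, the group ${\rm Ext}^1(\sB,N')$
injects into a sum of copies of $H^1(N'\{m'\})$. Consequently
${\rm Ext}^1(\sB,V)\to{\rm Ext}^1(\sB,N')$ is zero. So the composite
$\sD^1\otimes V\to V\to N'$, in which the first map is the connection, extends
to a linear map
$$\alpha:\sD^1\otimes U_m\longrightarrow N'.$$
Its restriction to $U_m$ kills $U_m^+$, and induces a map
$\iota:N_{m,\nu}\to N'$ under $V$.

\vspace{5pt}\noindent{\em Step 3: the choice of $m$ and $\nu$.}
We have
\begin{equation}\label{incr}
\deg N'\{\nu\}-\deg N_{m,\nu}\{\nu\}
=\deg(\coker\iota)\{\nu\}-\deg(\ker\iota)\{\nu\}.
\end{equation}
Here $\deg(\coker\iota)\{\nu\}\geq0$, as $\coker\iota$ is a quotient of
$U_{m'}/V$, and $\deg(\ker\iota)\{\nu\}\leq0$. Let $m$ run through the
progression $m_0,m_0+c_1,\ldots$. For fixed $\nu$ the numbers (\ref{incr}) have
sum $O(p)$, by (\ref{bd}). So at least half of them are at most some
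$c_2=O(1)$. Fix $c_3>\max\{c_1,c_2\}$. For fixed $m$, only $O(1)$ values of
$\nu$ are within $c_3$ of a level of $U_m$. By counting pairs we can choose
$(m,\nu)$ such that (\ref{incr}) is at most $c_2$ and no level of $U_m$ is
within $c_3$ of $\nu$.

For this pair, $T_X\otimes U_m^+$ has levels $<\nu$, so $\alpha$ factors
through $\sD^1\otimes N_{m,\nu}$. Every nonzero subsheaf of $N_{m,\nu}\{\nu\}$
has degree $<-c_2$, so $\iota$ is injective. If $\coker\iota$ had positive
rank, it would contribute at least $\delta p/4$ to (\ref{incr}). So it is
torsion, of degree $\leq c_2$.

Let $N=N_{m,\nu}^{\vee\vee}$ and let $\Gamma$ be the divisor of $\det\iota$.
Then $N'\subseteq N(\Gamma)$. So $\alpha$ defines a (possibly nonintegrable)
connection $\nabla:N\to N(\Gamma)\otimes\Omega^1_X$, for which the natural map
$\phi:V\to N$ is horizontal. The curvature vanishes on $\phi(V)$, so it induces
a map $U_m/V\to N(2\Gamma+K_X)$. The levels of the target are at least
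$\nu-O(1)>m$. Hence the curvature is zero.

\vspace{5pt}\noindent{\em Step 4: the three properties.}
Properties (1) and (2) are clear. For (3), a finite locally free resolution
reduces us to locally free $\sG$. The complex $[V\to N_{m,\nu}]$ is
quasi-isomorphic to $[U_m^+\to U_m/V]$, and it differs from $G(\phi)$ by a
quotient of finite length in degree $0$. For $j\geq\nu+O(1)$ the sheaf
$(U_m/V)\otimes\sG\{j\}$ is acyclic. Also $H^2(U_m^+\otimes\sG\{j\})=0$ by
Serre duality, since the levels of $U_m^+$ are $<\nu$.
\end{proof}

\subsection{Removing the irregular singularities}

We shall enlarge $N$ by applying logarithmic vector fields, as in the
saturation process of G\'erard and Levelt [GL]. The point is that this creates
no higher cohomology. By the following lemma, after a bounded number of steps
only the Euler field contributes, and the Euler field is globally defined along
each component of the polar divisor.

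\begin{lemma}\label{formal}
Let $\kappa$ be a field of characteristic $0$ with a derivation $\partial$. Let
$M$ be a finite dimensional $\kappa((y))$-vector space with commuting operators
$\xi$ and $\eta$, which satisfy the Leibniz rule for $y\,\partial/\partial y$
and for $\partial$ (acting on coefficients). For a lattice $M_0$ put
$M_k=\sum_{i+j\leq k}\kappa[[y]]\,\xi^i\eta^jM_0$. Then $M_{k+1}=M_k+\xi M_k$
for $k\gg0$.
\end{lemma}

\begin{proof}
The assertion says that $\eta$ lies in the radical of
$(\xi)+{\rm Ann}(\gr M_\bullet)$ in $\kappa[[y]][\xi,\eta]$. The radical of the
annihilator is independent of the good filtration, and can only grow on passing
to a submodule [HTT, Appendix~D]. So we may enlarge $M_0$. By faithful flatness
we may also extend scalars to $\kappa'((y^{1/n}))$, with $\kappa'/\kappa$
finite.

By the Levelt--Turrittin theorem [Le] we can then write $M=\bigoplus_gM^g$,
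where the $g\in y^{-1/n}\kappa'[y^{-1/n}]$ are distinct and
$\xi'=\xi-y\,\partial g/\partial y$ is regular singular on $M^g$. For
$g\neq g'$, the component $M^g\to M^{g'}$ of $\eta$ is linear and commutes with
$\xi$, so it is zero. Choose a $\xi'$-stable lattice $\Lambda^g\subset M^g$ on
which no two eigenvalues of the residue $A_0$ differ by a nonzero element of
$\frac1n\Z$. The operator $\eta'=\eta-\partial g$ commutes with $\xi'$. If its
matrix had a leading term $B_0y^{-b}$ with $b>0$, we would get
$[A_0,B_0]=bB_0$, which is impossible. So $\eta'$ preserves $\Lambda^g$.

After scaling by a power of $y$, we may replace $M_0$ by $\bigoplus\Lambda^g$.
For $g\neq0$ the pole order of $y\,\partial g/\partial y$ equals that of $g$,
and the pole order of $\partial g$ is no larger. Hence
$M_k=\Lambda^0\oplus\bigoplus_{g\neq0}g^k\Lambda^g$, and the assertion is
clear.
\end{proof}

\begin{prop}\label{log}
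Over $\C$ there are a birational morphism $\rho:Y\to X$ from a smooth surface,
an snc divisor $D$ whose components span ${\rm NS}(Y)_\Q$, and a very ample
$\sA=\sO_Y(\sum n_ZZ)$ with all $n_Z>0$, for which the following holds. On the
reductions there are a vector bundle $\bar N$ of rank $O(1)$ with a logarithmic
connection, a horizontal map $\bar\phi:\rho^*V\to\bar N$, and integers
$b,j\in[\nu,\nu+O(1)]$ such that
\begin{enumerate}
\item all levels of $\bar N$ are $\geq b$;
\item $(\coker\bar\phi)\{m\}$ is generically generated by global sections;
\item $\chi(\bar N\otimes\sA\{j\})-\chi(\rho^*V\otimes\sA\{j\})
\geq\delta^2p^2/32$.
\end{enumerate}
Here the twists $\{\cdot\}$ are pulled back from $X$, and degrees and levels on
$Y$ are taken with respect to $\sA$.
\end{prop}

\begin{proof}
By (R2), $\Gamma$ is the reduction of a divisor over $\C$. Let $\rho$ be a log
resolution of it. Add general very ample curves to its reduced preimage, to get
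an snc divisor $D$ whose components span ${\rm NS}(Y)_\Q$ and which is the
support of an effective ample divisor. The bundle $\sA$ will be a large
multiple of this ample divisor.

Put $T=T_Y(-\log D)$ and $Q=\coker\phi$. Define subsheaves of $\rho^*N(*D)$ by
$$N_0=\rho^*N,\qquad N_{k+1}=N_k+\nabla_TN_k,$$
and let $\gr_k=N_k/N_{k-1}$ for $k\geq1$. As $\nabla$ is integrable,
$\bigoplus\gr_k$ is a module over ${\rm Sym}\,T$ generated by $\gr_1$. As
$\phi$ is horizontal, $\gr_1$ is a quotient of $T\otimes\rho^*Q$. There is
$a=O(1)$ with $N_1\subseteq N_0(aD)$. Then $\sO_Y(-aD)$ kills every $\gr_k$.

\vspace{5pt}\noindent{\em Step 1: the Euler field.}
Let $x,y$ be coordinates at the generic point of a component $Z=\{y=0\}$. On
each reduction the completed local ring is $k_s(Z)[[y]]$. The matrices of
$y\,\partial/\partial y$ and $\partial/\partial x$ on $N_0$ have poles of order
$\leq a$. Taking the ultraproduct of their coefficients, we obtain the
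situation of Lemma~\ref{formal}, with $\kappa$ the ultraproduct of the fields
$k_s(Z)$. For a fixed $k$ the conclusion of that lemma involves only finitely
many coefficients, so it holds on almost all reductions.

The field $y\,\partial/\partial y$ restricts to a canonical global section
$\xi_Z$ of $T|_Z$. We have shown that, for some $k_0\geq1$ independent of $p$,
the map $\xi_Z:\gr_k|_Z\to\gr_{k+1}|_Z$ is generically surjective for $k=k_0$.
Multiplying by ${\rm Sym}\,T$ gives the same for all $k\geq k_0$. So for every
$k\geq1$ there is a generically surjective map
\begin{equation}\label{gen}
(T^{\otimes i}\otimes\rho^*Q)|_Z\longrightarrow\gr_k|_Z,\qquad
i=\min\{k,k_0\}.
\end{equation}

\vspace{5pt}\noindent{\em Step 2: acyclicity.}
Take $\sA$ so large that $R^1\rho_*\sA=0$ and
$H^1(Z,T^{\otimes i}\otimes\sA(-D'))=0$ for all $Z$, all $i\leq k_0$ and all
$0\leq D'\leq aD$. By Proposition~\ref{mero}(3) there is an integer
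$\nu_1\in[\nu,\nu+O(1)]$ such that, for $j\geq\nu_1$, the complex
$\rho^*G(\phi)\otimes\sA\{j\}$ is acyclic and $Q\{j\}$ is $0$-regular, hence
globally generated. The sheaf $\gr_k$ is filtered by quotients of the sheaves
$\gr_k|_Z(-D')$. By (\ref{gen}), $\gr_k\otimes\sA\{j\}$ is acyclic. Therefore
\begin{equation}\label{acy}
[\rho^*V\to N_k]\otimes\sA\{j\}\ \text{ is acyclic for all }k\geq0
\text{ and }j\geq\nu_1.
\end{equation}

\vspace{5pt}\noindent{\em Step 3: a coherent quotient.}
For real $b$, let $S^b$ be the subspace of the generic fibre of $N$ spanned by
those subsheaves of the $N_k$ whose levels are all $<b$. It increases with $b$.
For a subsheaf $\sF\subseteq N_k$, the sheaf $(\sF+\nabla_T\sF)/\sF$ is a
quotient of $T\otimes\sF$. Hence $\nabla_TS^b\subseteq S^{b+c_4}$ for some
positive integer $c_4=O(1)$. As $\rk N=O(1)$, there is an integer
$b\in[\nu_1,\nu_1+O(1)]$ with $S^b=S^{b+c_4}$. Then $S^b$ is horizontal.

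For $k\gg0$ the sheaf $N_k^+=N_k\cap S^b$ is the part of the HN filtration of
$N_k$ with levels $<b$. The sheaves $N_k/N_k^+$ increase with $k$, and their
degrees are bounded above because their levels are $\geq b$. So their double
duals are eventually equal to one vector bundle $\bar N$. It is stable under
$T$, and it satisfies (1) and (2).

\vspace{5pt}\noindent{\em Step 4: the Euler characteristic.}
Fix an integer $j\in[b,b+O(1)]$ such that $H^2(N_k^+\otimes\sA\{j\})=0$, which
is possible by Serre duality. By (\ref{acy}), the complex
$G=G(\bar\phi)\otimes\sA\{j\}$ is acyclic. Apply (\ref{neg}) to a smooth curve
in $|\sA|$. It shows that $H^0(\rho^*V\otimes\sA\{j\})=0$, and that
$H^1(X,V\{j\})$ injects into $H^1(\rho^*V\otimes\sA\{j\})$. Thus
$$\chi(G)=\dim{\mathbb H}^0(G)\geq
\dim\ker\bigl(H^1(V\{j\})\to H^1(N\{j\})\bigr).$$
By Proposition~\ref{mero}(1), this kernel contains all multiples of a nonzero
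class in $H^1(V\{m\})$ by sections of $\sO_X((j-m)H)$. By Lemma~\ref{inj} its
dimension is at least $h^0((j-m)H)\geq(j-m)^2/2\geq\delta^2p^2/32$.
\end{proof}

\section{Extremal connections and the threshold in characteristic $0$}

We keep Notations~\ref{hyp} and the data of Proposition~\ref{log}. Put
$\sE=\rho^*F^*E$ and
$$\sL=\omega_Y\otimes\sA\{j\}^{-1},\qquad \sL'=\sO_Y\{b-1\}^{-1},\qquad
d(\sF)=c_1(\sF\otimes\sL')\cdot\sA.$$
The degrees of $\sL$ and $\sL'$ differ by $O(1)$. Their classes, divided by
$p$, tend to $\rho^*(L+tH)$, where
$$t=-\lim j/p\geq\epsilon-\delta>0.$$

Let $\sF$ be a torsion free sheaf with a logarithmic connection. Call $\sF$
{\em positive} if $d>0$ on all its nonzero horizontal torsion free quotients,
and {\em nonpositive} if $d\leq0$ on all its horizontal subsheaves. Both
properties are stable under extensions. The HN filtration for connections gives
a positive horizontal subsheaf $\sF^+\subseteq\sF$ such that $\sF/\sF^+$ is
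torsion free and nonpositive.

\begin{defn}
A pair $(P,u)$ is {\em admissible} if $P$ is a positive torsion free sheaf with
logarithmic connection, and $u:P\to\sE$ is a horizontal map with nonpositive
kernel.
\end{defn}

By Proposition~\ref{log} and Serre duality, $P_0=\bar N^\vee$ with the map
$\bar\phi^\vee$ is admissible, and
$$\chi(P_0\otimes\sL)\geq\chi(\sE\otimes\sL)+\delta^2p^2/32.$$

Choose a constant $C_0$ with $h^0(\sE\otimes\sL)\leq(C_0-1)p^2$ and
$|\chi(\sE\otimes\sL)|\leq C_0p^2$. Choose $\gamma>0$ with
$\gamma\rk P_0\leq\delta^2/64$, and put
$$\Phi(P)=\chi(P\otimes\sL)-\gamma p^2\rk P,\qquad r_0=2C_0/\gamma.$$
Let $(P,u)$ be admissible of rank $\leq2r_0$. By Lemma~\ref{slopes}, both
$h^2(P\otimes\sL)$ and $h^0(\ker u\otimes\sL)$ are $O(1)$. Hence
\begin{equation}\label{up}
\chi(P\otimes\sL)\leq C_0p^2,\qquad 0\leq d(P)\leq d(u(P))\leq O(p).
\end{equation}
Among these pairs, fix one which maximizes the triple $(\Phi(P),d(P),\rk P)$ in
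the lexicographic order. Comparison with $P_0$ gives
\begin{equation}\label{gain}
\chi(P\otimes\sL)\geq\Phi(P)\geq\chi(\sE\otimes\sL)+\delta^2p^2/64.
\end{equation}
Together with (\ref{up}) this forces $\rk P\leq r_0$. So $P$ is extremal even
among pairs of twice its rank. It is locally free, since otherwise
$P^{\vee\vee}$ would have larger $\Phi$.

The next lemma is an infinitesimal form of the principle that rigid objects are
nilpotent (Simpson [Si] for Higgs fields, Esnault and Groechenig [EG] for the
$p$-curvature).

\begin{lemma}\label{nil}
The $p$-curvature $\psi$ of $P$ is nilpotent.
\end{lemma}

\begin{proof}
We use the notation of subsection~\ref{cartier}. Let $\varepsilon^2=0$. By
(\ref{DI}) the connections $\nabla+\varepsilon\zeta_\alpha\psi$ on
$P[\varepsilon]|_{U_\alpha}$, which are integrable, glue along
$1+\varepsilon h_{\alpha\beta}\psi$. We obtain an extension of logarithmic
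connections
$$0\longrightarrow\varepsilon P\longrightarrow\tilde P
\stackrel{\pi}{\longrightarrow}P\longrightarrow0.$$
The $p$-curvature of $\sE$ is zero, so $u\psi=0$. Therefore the local formula
$v(f+\varepsilon f')=u(f')$ defines a horizontal map $v:\tilde P\to\sE$.

Put $P_2=(\ker v)^+$ and $P_1=\tilde P/P_2$. The pair $(P_1,v)$ is admissible,
as $P_1$ is a torsion free quotient of the positive sheaf $\tilde P$. The pair
$(P_2,u\pi)$ is also admissible, as its kernel lies in an extension of $\ker u$
by $\ker u$. Both have rank $\leq2r_0$. Their triples $(\Phi,d,\rk)$ add up to
twice that of $P$. By maximality, each of them equals that of $P$.

The kernel of $\pi:P_2\to P$ lies in $\varepsilon\ker u$, so it has $d\leq0$.
Since $d(P_2)=d(P)$, the cokernel has $d\leq0$ too. As $P$ is positive, the
cokernel is torsion. The ranks being equal, $P_2\to P$ is generically an
isomorphism. So the extension splits at the generic point: there is a rational
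endomorphism $w$ of $P$ with $\nabla w=-\zeta_\alpha\psi$. It follows that
$$d\tr(w\psi_i^n)=-\sum_l\tr(\psi_l\psi_i^n)\dlog x_l\qquad(n\geq0).$$
The coefficients on the right are traces of horizontal endomorphisms, hence
$p$-th powers. The Cartier operator kills exact forms and sends $f^p\dlog x_l$
to $f\dlog x_l$. So $\tr\psi_i^{n+1}=0$ for all $n\geq0$. As $\rk P<p$, each
$\psi_i$ is nilpotent.
\end{proof}

By Proposition~\ref{OV} we can write $P=C^{-1}B_*$, with distinct weights on
each component. We again write $u$ for the corresponding map $B\to\rho^*E$.

\begin{lemma}\label{bounded}
The bundles $B$, with $\theta$, $u$ and the flags, lie in a bounded family.
\end{lemma}

\begin{proof}
Let $Q$ be a generalized eigenbundle of the residue on $P|_Z$. The subsheaf
$P'=\ker(P\to Q)$ is horizontal, and $(P'^+,u)$ is admissible. The sheaf
$\sF=P'/P'^+$ is nonpositive. Its horizontal torsion free quotients have
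$d\geq-O(1)$, because $P$ is positive and $d(P/P')=O(1)$. So
$\chi(\sF\otimes\sL)\leq O(1)$ by Lemma~\ref{slopes}. Now
$$\Phi(P)\geq\Phi(P'^+)\geq\Phi(P)-\chi(Q\otimes\sL)-O(1).$$
Hence $\deg Q\geq-O(p)$. By Proposition~\ref{OV}(4), all the degrees $d_{Z,i}$
are bounded below.

By (\ref{up}), $\sum n_Zd_{Z,i}=c_1(B)\cdot\sA=O(1)$. As all $n_Z>0$, we get
$d_{Z,i}=O(1)$. The components of $D$ span ${\rm NS}(Y)_\Q$, so
$c_1(B)\cdot K_Y=O(1)$ and $c_1(B)\cdot c_1(\sL)=O(p)$. By (\ref{up}) and
(\ref{gain}), $\chi(P\otimes\sL)=O(p^2)$. Riemann--Roch,
Proposition~\ref{OV}(1) and (\ref{chern}) now give $\ch_2(B)=O(1)$. So only
finitely many Hilbert polynomials occur.

A horizontal subsheaf of $P$ is an extension of a subsheaf of $\sE$ by a
horizontal subsheaf of $\ker u$, so its degree is at most $O(p)$. By
Proposition~\ref{OV}(2) and Lemma~\ref{slopes}(2), $\mu_{\max}(B)\leq O(1)$. On
the geometric fibres of a smooth projective family, the torsion free sheaves
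with a given Hilbert polynomial and with $\mu_{\max}$ bounded above form a
bounded family, also in mixed characteristic ([Ma], [L, \S4]). Thus the $B$ are
bounded, and hence so are $\theta$ and $u$. The flags are bounded since their
degrees are.
\end{proof}

\begin{prop}\label{upper}
Under the assumptions of Notations~\ref{hyp}, $E\tw{L+tH}$ has a Higgs
obstruction for some $t>0$.
\end{prop}

\begin{proof}
By Lemma~\ref{bounded} and (R2), the bundle $B$, the maps $\theta$ and $u$, and
the flags are reductions of such data over $\C$. As weights over $\C$ take the
limits of the weights on the reductions. A saturated $\theta$-stable subsheaf
$B'$ over $\C$ gives saturated horizontal subsheaves $P'\subseteq P$ on the
reductions. They satisfy $d(P')\leq d(P)$, and also $d(P')\leq0$ if $u(B')=0$.
Dividing by $p$ and passing to the limit gives (O1) and (O2), by
Proposition~\ref{OV}. Dividing (\ref{gain}) by $p^2$ gives (O3).
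\end{proof}

\begin{proof}[Proof of Theorem~B]
Fix a generic sequence and an ultrafilter as in subsection~\ref{ultra}, and let
$\tau^*$ be the limit of $\tau(E_s,L_s)$ along it. It is bounded above, by
Lemma~\ref{reg} applied to $E$ and Fujita's theorem. By
Proposition~\ref{lower}, $\tau^*\geq\tau_\infty(E,L)$. Suppose that there is a
rational $t_0$ with $\tau_\infty(E,L)<t_0<\tau^*$. Then $E\tw{L+t_0H}$ is
ample, and Proposition~\ref{upper} applies to $L+t_0H$. It gives a Higgs
obstruction for $E\tw{L+(t_0+t)H}$ with $t>0$, contrary to the definition of
$\tau_\infty$. Hence $\tau^*=\tau_\infty(E,L)$, whatever the sequence and the
ultrafilter.
\end{proof}

\begin{proof}[Proof of Theorem~C]
The bundle $E_s$ is $F$-ample if and only if $\tau(E_s)<0$. Now apply
Theorem~B.
\end{proof}

\section{The $F$-threshold $c^I(\m)$ in characteristic $0$}

\begin{notations}
Let $(R,I)$ be a graded pair of dimension three and $X_0=\Proj R$. Let
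$f_1,\ldots,f_\mu$ be homogeneous generators of $I$, of degrees
$d_1\leq\cdots\leq d_\mu$. Let $J$ be the set of $j$ for which
$I_j=(f_1,\ldots,f_j)$ is $\m$-primary. For $j\in J$ the syzygy bundle
$E_j={\rm Syz}(f_1,\ldots,f_j)$ is defined by
\begin{equation}\label{syz}
0\longrightarrow E_j\longrightarrow\bigoplus_{i\leq j}\sO_{X_0}(-d_i)
\longrightarrow\sO_{X_0}\longrightarrow0.
\end{equation}
\end{notations}

As with the $\mu$-reduction bundles of [T], generators of too large a degree
have to be discarded.

\begin{lemma}\label{ct}
In characteristic $p$ we have $c^I(\m)=\min_{j\in J}\tau(E_j)$.
\end{lemma}

\begin{proof}
We have $R_n=H^0(\sO_{X_0}(n))$ for $|n|\gg0$. Let $t$ be a real number which
is not an integer, and put $n=\lceil tq\rceil$ with $q\gg0$. If $t>\tau(E_j)$
then $H^1(F^{e*}E_j(n))=0$. The Frobenius pull back of (\ref{syz}) then shows
that $R_n\subseteq I_j^{[q]}$. (Here $t>0$, since $E_j$ is not nef.) So
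$c^I(\m)\leq t$.

Conversely let $t>c^I(\m)$, and let $j$ be the number of $i$ with $d_i<t$. Then
$R_{n+1}\subseteq I_j^{[q]}$, so $j\in J$. The line bundles $\sO_{X_0}(l)$ and
$\sO_{X_0}(l-qd_i)$, for $l\geq n$ and $i\leq j$, are acyclic. Hence
$F^{e*}E_j$ is $(n+2)$-regular. By Lemma~\ref{reg}, $\tau(E_j)\leq t$.
\end{proof}

Let $\sigma:X\to X'\to X_0$ be a resolution of the normalization $X'$ of $X_0$,
and let $H_0$ be the pull back of a hyperplane section. Choose an effective
divisor $\Sigma$, exceptional over $X'$, and an integer $a>0$ such that
$H=aH_0-\Sigma$ is very ample. On $X$ we compute $\tau$ and $\tau_\infty$ with
respect to $H$.

\begin{lemma}\label{res}
Let $E$ be a vector bundle on $X_0$ in characteristic $p$, let $t\in\Q$ and let
$\epsilon>0$.
\begin{enumerate}
\item If $\tau(E)<t$ then $\tau(\sigma^*E,tH_0)\leq0$.
\item If $\tau(\sigma^*E,tH_0)<\epsilon$ then $\tau(E)\leq t+a\epsilon$.
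\end{enumerate}
\end{lemma}

\begin{proof}
The divisors $\fl{qtH_0}-\fl{qt}H_0$ are finite in number, so we may use
$\fl{qt}H_0$ in Definition~\ref{tau}.

(1) For $e\gg0$ the bundle $F^{e*}E$ is $(\fl{qt}-c)$-regular. Apply
Lemma~\ref{reg} with $g=\sigma$, and Fujita's theorem.

(2) Let $t'>t+a\epsilon$ and $e\gg0$. Every $n\geq t'q$ has the form
$\fl{qt}+ab-i$ with $b\geq\epsilon q$ and $0\leq i<a$. By hypothesis
$\sigma^*(F^{e*}E(n))(-b\Sigma)$ is acyclic. As $-\Sigma$ is ample over $X'$,
the sheaf $\sO_X(-b\Sigma)$ has no higher direct images on $X'$. Its direct
image is an ideal of finite colength. So the pull back of $F^{e*}E(n)$ to $X'$
is acyclic. Since $t'$ was arbitrary, a resolution by sums of powers of
$\sO(1)$ shows that the same holds after tensoring with any fixed coherent
sheaf on $X'$.

This passes to $X_0$ by the usual d\'evissage for a finite surjective map.
Namely, let $\sG$ be a coherent sheaf on an integral subscheme of $X_0$. Then
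some $\sG^{\oplus r}$ receives a generic isomorphism from the direct image of a
coherent sheaf on $X'$, and we conclude by induction on the dimension of the
support.
\end{proof}

\begin{proof}[Proof of Theorem~A]
After shrinking $\Spec A$, the set $J$ is the same for all reductions. If $X_0$
is smooth, then (1) and (2) follow from Lemma~\ref{ct} and Theorem~B.

In general choose $\sigma$, $\Sigma$ and $a$ over $\C$, and fix a generic
sequence and an ultrafilter. For $j\in J$ let $\tau_j^*$ be the limit of
$\tau(E_{j,s})$, and let $t\in\Q$. Apply Lemma~\ref{res} to the reductions, and
Theorem~B on $X$. If $t>\tau_j^*$, we get
$\tau_\infty(\sigma^*E_j,tH_0)\leq0$. Conversely this inequality implies
$\tau^*_j\leq t+a\epsilon$ for every $\epsilon>0$. So $\tau_j^*$ does not
depend on the sequence or the ultrafilter. By Lemma~\ref{ct}, the limit
$c^I_\infty(\m)$ exists, and
\begin{equation}\label{sing}
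c^I_\infty(\m)=\min_{j\in J}\ \inf\{t\in\Q\mid
\tau_\infty(\sigma^*E_j,tH_0)\leq0\}.
\end{equation}
\end{proof}

\begin{rmk}
The choice $B=0$ is a Higgs obstruction exactly when $\ch_2(E\tw{\Lambda})<0$.
For a smooth surface of degree $d$ in ${\mathbb P}^3$ and $I=\m$, the syzygy
bundle of the four coordinates has $\ch_2(E\tw{tH})=d(3t-2)(t-2)/2$. Hence
$c^{\m}_\infty(\m)\geq2$.

Other obstructions can give more. Suppose $\Omega^1_X$ is ample and
$c_1^2>2c_2$, as for a compact ball quotient. For $t$ near $0$, the twisted
bundle $\Omega_X^1\tw{tH}$ is ample and has positive $\ch_2$. Take $D=0$ and
$B=\Omega^1_X\oplus\sO_X$, with the tautological Higgs field
$\Omega^1_X\to\sO_X\otimes\Omega^1_X$ and with $u$ the projection. A nonzero
saturated Higgs subsheaf contains $\sO_X$, so (O1) and (O2) hold for small
$t<0$. The two sides of (O3) differ by $t^2H^2/2$. Thus
$\tau_\infty(\Omega^1_X)\geq0$.
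\end{rmk}

\begin{rmk}
For curves, [T] also proves that $c^{I_s}(\m_s)\geq c^I_\infty(\m)$ for large
$p$, with a difference of size $O(1/p)$. We do not prove an analogue of either
statement for surfaces, and Theorem~C leaves the case $\tau_\infty(E)=0$
undecided. The method does not reach $\dim R\geq4$. It depends on reflexive
sheaves being locally free, and on slopes controlling every cohomology group
but one.
\end{rmk}

\end{document}
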